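\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\Cpx{{\mathbf C}}
\newcommand\Reals{{\mathbf R}}
\newcommand\Disc{{\mathbf D}}
\newcommand\Mcal{{\mathcal M}}
\newcommand\Nc{{\mathcal N}}
\newcommand\Sc{{\mathcal S}}
\newcommand\Yc{{\mathcal Y}}
\newcommand\Ic{{\mathcal I}}
\newcommand\Mass{{\mathbf M}}
\newcommand\Flat{{\mathbf F}}
\newcommand\eps{\epsilon}
\newcommand\dbar{\bar\partial}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Det{\operatorname{Det}}
\newcommand\supp{\operatorname{supp}}
\newcommand\spec{\operatorname{spec}}

\begin{document}

\title[Horn's problem for normal operators]{On Horn's problem for normal operators in finite von~Neumann algebras}
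\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the possible spectral distributions of normal elements $a$, $b$ and $a+b$ of a finite von Neumann algebra.
We prove that every triple of distributions that occurs in some finite von Neumann algebra also occurs in the ultrapower $R^\omega$ of the hyperfinite II$_1$--factor, and is therefore a limit of approximate matrix solutions.
Thus, although Connes' embedding problem has a negative answer, Horn's problem for normal operators cannot detect this.
The same holds for commuting tuples of self--adjoint operators of any length.
We also characterize the possible distributions of the pencil spanned by $a$ and $b$ by a system of linear inequalities.
The main step attaches to a commuting pencil a closed positive current, which takes the place of the joint spectral curve of a matrix pencil.
We then approximate this current by almost holomorphic Riemann surfaces and build a new pencil from their Hardy spaces.
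No Schubert calculus is used.
\end{abstract}

\maketitle

\section{Introduction and description of results}

Suppose that $A$, $B$ and $A+B$ are normal matrices. How are their three spectra related?
For Hermitian matrices the answer is given by Horn's inequalities, through the work of Klyachko and of Knutson and Tao; see~\cite{F00}.
Much less is known in the normal case.
Wielandt~\cite{W55} found the possible positions of a single eigenvalue of a sum of two normal matrices, and Cao and Woerdeman~\cite{CW} solved a normal variant of Horn's problem when one summand has rank one.

The question also makes sense in a von Neumann algebra $\Mcal$ with a normal, faithful, tracial state $\tau$, where the list of eigenvalues is replaced by the spectral distribution.
Bercovici and Li~\cite{BL06} solved the self--adjoint problem in $R^\omega$.
Collins and Dykema~\cite{CD09} proved a family of Horn inequalities in all finite von Neumann algebras.
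They also proposed looking for a non--embeddable algebra by prescribing distributions of $a$, $b$ and $a+b$ that matrices cannot approach.
For self--adjoint $a$ and $b$ this was ruled out by Bercovici, Collins, Dykema, Li and Timotin~\cite{BCDLT}, who proved all the Horn inequalities by solving Schubert intersection problems in the lattice of projections.

We now know that non--embeddable algebras exist~\cite{JNVWY}, and there are explicit polynomials whose traces separate them from matrices~\cite{WZ}.
By~\cite{CD08}, it follows that spectral distributions of sums with matrix coefficients can make the same distinction.
One may thus return to the proposal of~\cite{CD09} with normal operators in place of self--adjoint ones.
The method of~\cite{BCDLT} does not apply to them, since complex spectra are not ordered and there is no list of inequalities to verify.
We show that the answer is nevertheless the same.

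\begin{thm}\label{thm:normal}
Let $a,b\in\Mcal$ be such that $a$, $b$ and $a+b$ are normal.
Then there are $\tilde a,\tilde b\in R^\omega$ such that $\tilde a$, $\tilde b$ and $\tilde a+\tilde b$ are normal and have the same distributions as $a$, $b$ and $a+b$, respectively.
Consequently, there are bounded sequences of normal matrices $A_j$, $B_j$, $C_j$ whose eigenvalue distributions converge to these three distributions, and such that $\|A_j+B_j-C_j\|_2\to0$ in the normalized Hilbert--Schmidt norm.
\end{thm}

We prove a more general statement, which also describes the solutions.

\begin{defi}
A {\em commuting pencil} of length $d$ is a pair of $d$--tuples $(a_k)$, $(b_k)$ of self--adjoint elements of $\Mcal$ such that, for each $\theta\in\Reals$, the operators
\[
x_k(\theta)=a_k\cos\theta+b_k\sin\theta\qquad(1\le k\le d)
\]
commute with each other.
Their joint distribution on $\Reals^d$ is denoted $\mu_\theta$.
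\end{defi}

The commutator $[sa_k+tb_k,sa_l+tb_l]$ is a quadratic form in $(s,t)$.
Hence we have a commuting pencil as soon as each of the three tuples $(a_k)$, $(b_k)$ and $(a_k+b_k)$ is commutative.
Taking real and imaginary parts, the case $d=2$ is exactly that of Theorem~\ref{thm:normal}.

We collect the measures $\mu_\theta$ into one measure.
Write points of $\Cpx^{1+d}$ as $u=(u_0,\ldots,u_d)=(z,\lambda)$, and let
\[
\Yc=\{(e^{2i\theta},e^{i\theta}v)\mid\theta\in\Reals,\ v\in\Reals^d\}
=\{(z,\lambda)\mid|z|=1,\ \lambda=z\bar\lambda\}.
\]
The {\em distribution of the pencil} is the probability measure $\sigma$ on $\Yc$ given by
\begin{equation}\label{eq:sigma}
\int F\,d\sigma=\frac1\pi\int_0^\pi\!\!\int_{\Reals^d}F(e^{2i\theta},e^{i\theta}v)\,d\mu_\theta(v)\,d\theta .
\end{equation}
The moments of $\mu_\theta$ are continuous in $\theta$, so $\sigma$ determines every $\mu_\theta$.
Let $\vartheta=\frac1{2\pi}\,d\arg z$.
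We say that a smooth $1$--form $\alpha$ on $\Cpx^{1+d}$ {\em has density} $f$ if its pull--back to $\Yc$ equals $f\vartheta$.

\begin{thm}\label{thm:main}
For a compactly supported probability measure $\sigma$ on $\Yc$, the following are equivalent.
\begin{itemize}
\item[(i)] $\sigma$ is the distribution of a commuting pencil in some finite von Neumann algebra.
\item[(ii)] $\sigma$ is the distribution of a commuting pencil in $R^\omega$.
\item[(iii)] There is a compactly supported positive current $T$ of bidimension $(1,1)$ on $\Cpx^{1+d}$ such that $T(d\alpha)=\int f\,d\sigma$ whenever $\alpha$ has density $f$.
\item[(iv)] We have $\int f\,d\sigma\ge0$ whenever $f$ is the density of a real form $\alpha$ such that $d\alpha$ is nonnegative on every complex line.
\end{itemize}
\end{thm}

The inequalities~(iv) play the part of Horn's inequalities.
They are linear in $\sigma$ and involve no operators.
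Three measures on $\Cpx$ are the distributions of normal $a$, $b$ and $a+b$ if and only if they are $\mu_0$, $\mu_{\pi/2}$ and the dilation by $\sqrt2$ of $\mu_{\pi/4}$, for some $\sigma$ satisfying~(iv).
For $d=1$, Theorem~\ref{thm:main} and~\cite{BL06} give a new proof that the Horn inequalities hold in all finite von Neumann algebras.

For matrices, $T$ is normalized integration over half of the joint spectral curve of the pencil.
Such hyperbolic curves were used in Horn's problem by Speyer~\cite{Sp}, and were studied in higher codimension by Shamovich and Vinnikov~\cite{SV}.
Hein\"avaara~\cite{He} gave another description of the spectra of a pencil of two Hermitian matrices.
In a general $\Mcal$ there is no curve, and for $d\ge2$ no single determinant cuts out a substitute.
We build $T$ from Schultz's joint Brown measures~\cite{S06} and the symmetry of the resultant.
It is an analogue of the principal currents of Carey and Pincus~\cite{CP}.
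The way back to operators uses several classical ideas: Hardy spaces on a universal cover~\cite{AD}, Atiyah's $\Gamma$--trace~\cite{At}, Douglas' formula for the Dirichlet integral~\cite{Do}, and commutator trace formulas as in~\cite{HH}.
The duality between (iii) and~(iv) is of the kind used by Harvey and Lawson~\cite{HL}.

The paper is arranged as follows.
Section~\ref{sec:prelims} states the known results that we use.
In Section~\ref{sec:current} we construct the spectral current and prove (i)$\Rightarrow$(iii).
In Section~\ref{sec:surf} we prove (iii)$\Leftrightarrow$(iv) and approximate $T$ by Riemann surfaces.
In Section~\ref{sec:constr} we construct a pencil in $R^\omega$ from these surfaces and finish the proofs.
Section~\ref{sec:remarks} records two questions that we leave open.

\section{Preliminaries concerning Brown measures and currents}
\label{sec:prelims}

\subsection{Joint Brown measures}

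On $M_m(\Mcal)$ we use the unnormalized trace $\Tr\otimes\tau$ and the Fuglede--Kadison determinant $\Det X=\exp(\Tr\otimes\tau)(\log|X|)$.
It is multiplicative, and on block triangular matrices it is the product of the determinants of the diagonal blocks~\cite{B86}.
The next theorem is due to Schultz~\cite[Theorems 6.6 and 7.1]{S06}, except for the last assertion, which is from~\cite{CDSZ}.
We have rescaled the measure to fit our trace.

\begin{thm}\label{thm:Schultz}
Let $X=(X_0,\ldots,X_d)$ be commuting elements of $M_m(\Mcal)$.
There is a unique compactly supported positive measure $\nu_X$ on $\Cpx^{1+d}$, of mass $m$, such that
\[
\log\Det q(X)=\int\log|q|\,d\nu_X
\]
for every polynomial $q$.
The measure $q_*\nu_X$ is $m$ times the Brown measure of $q(X)$; in particular, $\int q\,d\nu_X=(\Tr\otimes\tau)(q(X))$.
If $\sum_jA_j(X_j-u_j)=1$ for some $A_j\in M_m(\Mcal)$, then $u\notin\supp\nu_X$.
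\end{thm}

By uniqueness, $\nu_{X^*}$ is the complex conjugate of $\nu_X$.
Hence the last assertion also holds if $\sum_j(X_j-u_j)A_j=1$.

If $X$ depends norm--continuously on a parameter, then $\nu_X$ depends measurably on it.
Indeed, $\log\Det(q(X)-w)$ is upper semicontinuous in the parameter and $w$.
So $\nu_X(\psi\circ q)$ is measurable for $\psi\in C_c^\infty(\Cpx)$, and the functions $\psi\circ q$ have dense span in $C(K)$ for each compact $K$.

\subsection{Currents}

We write $dA$ for Lebesgue measure on $\Cpx$, $\Delta$ for the Laplacian, and $\Omega=\frac i2\sum_jdu_j\wedge d\bar u_j$.
A {\em positive current of bidimension $(1,1)$} is a functional $T$ on $2$--forms which vanishes in bidegrees $(2,0)$ and $(0,2)$ and is given by
\begin{equation}\label{eq:Tjk}
T\big(F\,\tfrac i2\,du_j\wedge d\bar u_k\big)=\int F\,dT_{jk},
\end{equation}
where $(T_{jk})$ is a positive semidefinite matrix of Radon measures.
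Its mass measure is $\|T\|=\sum_jT_{jj}$, so that its mass is $T(\Omega)$.

We denote mass and flat norm by $\Mass$ and $\Flat$.
We need three facts from~\cite{Fe} about compactly supported currents with real coefficients.
In each of them $\delta>0$ is arbitrary, and all supports stay inside any open ball that contains the data.
\begin{itemize}
\item[(F1)] A normal $1$--cycle $Z$ can be written as $Q+\partial S$, where $Q$ is a polyhedral cycle supported within $\delta$ of $\supp Z$, and $S$ is normal with $\Mass(S)\le\delta$ \cite[4.2.9]{Fe}.
\item[(F2)] For a normal current $S$ there is a polyhedral chain $C$ with $\Flat(S-C)\le\delta$ and $\Mass(C)\le\Mass(S)+\delta$ \cite[4.1.23]{Fe}.
\item[(F3)] A polyhedral chain $Z$ can be written as $Z'+\partial C$, with $Z'$ and $C$ polyhedral and $\Mass(Z')+\Mass(C)\le\Flat(Z)+\delta$ \cite[4.2.23]{Fe}.
\end{itemize}

\subsection{The manifold $\Yc$}\label{subsec:Y}

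The set $\Yc$ is the fixed point set of the antiholomorphic involution $(z,\lambda)\mapsto(1/\bar z,\bar\lambda/\bar z)$, so it is a totally real submanifold.
On $\{z\ne0\}$, the formula
\[
r(z,\lambda)=\Big(\frac z{|z|},\ \frac12\Big(\lambda+\frac z{|z|}\bar\lambda\Big)\Big)
\]
defines a smooth retraction onto $\Yc$.
Put $\varphi(u)=|r(u)-u|^2$, and note that $\varphi(u)\ge(1-|z|)^2$.
At a point of $\Yc$, the real Hessian of $\varphi$ is positive semidefinite and its kernel is the tangent space of $\Yc$.
That space contains no complex line, so $dd^c\varphi=i\partial\dbar\varphi$ is strictly positive at the points of $\Yc$.

\section{The spectral current of a commuting pencil}
\label{sec:current}

Fix a commuting pencil in $\Mcal$. Let $y_k=(a_k+ib_k)/2$ and
\[
\xi_k(z)=y_k+zy_k^*,\qquad\text{so that}\qquad\xi_k(e^{2i\theta})=e^{i\theta}x_k(\theta).
\]
The $\xi_k$ commute on the unit circle, hence they commute in the polynomial ring $\Mcal[z]$.
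For $p\in\Cpx[z,\lambda]$, write $\hat p=p(z,\xi(z))\in\Mcal[z]$.
Let
\[
\Sc=\{(z,\lambda)\mid\lambda_k\in\spec\xi_k(z)\text{ for all }k\}.
\]
This set is closed, and $|\lambda_k|\le\|y_k\|(1+|z|)$ on it.

Call $p$ {\em monic of degree $m\ge1$} if $p-z^m$ has total degree less than $m$.
Then $p:\Sc\to\Cpx$ is proper, and $\hat p$ is a monic polynomial of degree $m$.
So
\[
V_p=\Mcal[z]/\hat p\,\Mcal[z]
\]
is a free right $\Mcal$--module with basis $1,z,\ldots,z^{m-1}$.
Left multiplication by $z,\xi_1,\ldots,\xi_d$ preserves $\hat p\,\Mcal[z]$, and so defines a commuting tuple $X^p$ in $M_m(\Mcal)$.
Let $\nu_p$ be its joint Brown measure, of mass $m$.
One should think of $\nu_p$ as the intersection of the spectral curve with the hypersurface $p=0$.

\begin{lemma}\label{lem:slices}
Let $p$ and $q$ be monic.
\begin{itemize}
\item[(a)] $\nu_p$ is supported in $\Sc\cap\{p=0\}$.
\item[(b)] For every polynomial $f$, the integral $\int f\,d\nu_{p-w}$ is a polynomial in $w\in\Cpx$.
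\item[(c)] $\int\log|q|\,d\nu_p=\int\log|p|\,d\nu_q$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Since $p(X^p)=0$, the measure is carried by $\{p=0\}$.
Suppose that $\xi_k(z_0)-\lambda_k$ has an inverse $c$.
In $\Mcal[z]$ we then have
\[
(\xi_k(z)-\lambda_k)c-(z-z_0)y_k^*c=1 .
\]
Multiplying on the right by the basis elements, we find $A,A'\in M_m(\Mcal)$ with $(X^p_k-\lambda_k)A+(X^p_0-z_0)A'=1$.
Thus $(z_0,\lambda)\notin\supp\nu_p$.

(b) By the division algorithm, the entries of $f(X^{p-w})$ are polynomials in $w$ with coefficients in $\Mcal$. Take the trace.

(c) Let $m$ and $m'$ be the degrees of $p$ and $q$, and let $W_k\subseteq\Mcal[z]$ consist of the polynomials of degree less than $k$.
Consider the maps $W_{m'}\oplus W_m\to W_{m+m'}$ given by
\[
S(f,g)=\hat pf+\hat qg,\qquad D(f,g)=\hat pf+g.
\]
In suitably ordered monomial bases, $D$ is triangular with ones on the diagonal.
Also, $D^{-1}S$ is block triangular, with diagonal blocks $1$ and $q(X^p)$.
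Therefore $\Det S=\Det q(X^p)$.
By symmetry, $\Det S=\Det p(X^q)$.
Now apply Theorem~\ref{thm:Schultz}.
\end{proof}

For monic $p$, define a positive measure on $\Sc$ by
\[
B_p=\int_\Cpx\nu_{p-w}\,dA(w).
\]
By Lemma~\ref{lem:slices}(a), $B_p(K)\le m\cdot\operatorname{area}(p(K))$ for compact $K$, so $B_p$ is a Radon measure.
If $q$ is monic and $\psi\in C_c^\infty(\Cpx)$, then the support of $\psi\circ q$ meets $\Sc$ in a compact set.
We may therefore pair $\psi\circ q$ with any distribution supported in $\Sc$.

\begin{lemma}\label{lem:recip}
For monic $p$ and $q$, $G\in C^\infty(\Cpx)$ and $\psi\in C_c^\infty(\Cpx)$, we have
\begin{equation}\label{eq:recip}
\int(\Delta G\circ p)\,(\psi\circ q)\,dB_p=\int(G\circ p)\,(\Delta\psi\circ q)\,dB_q .
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:slices}(c),
\[
\int\log|q-w'|\,d\nu_{p-w}=\int\log|p-w|\,d\nu_{q-w'}
\]
for all $w$ and $w'$.
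Multiply by $\phi(w)\Delta\psi(w')$, where $\phi\in C_c^\infty(\Cpx)$, and integrate in both variables.
The logarithms are locally integrable, uniformly on the compact sets involved, so Fubini's theorem applies.
We obtain~\eqref{eq:recip} for $G=\phi*\log|\cdot|$, whose Laplacian is $2\pi\phi$.

Both sides of~\eqref{eq:recip} depend only on the restriction of $G$ to an open disc containing $p(\Sc\cap\supp(\psi\circ q))$.
On this disc, any smooth $G$ is the sum of a function $\phi*\log|\cdot|$ and a harmonic function.
For harmonic $G$ the left side is zero.
So is the right side: for $G(w)=w^j$ and $G(w)=\bar w^j$ this follows from Lemma~\ref{lem:slices}(b), and for other harmonic $G$ it follows by locally uniform approximation.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\nu$ be a distribution on $\Cpx^{1+d}$ supported in $\Sc$.
If $\nu(\psi\circ q)=0$ for all monic $q$ and all $\psi\in C_c^\infty(\Cpx)$, then $\nu=0$.
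\end{lemma}
\begin{proof}
Let $g$ and $h$ be polynomials and let $m$ exceed their degrees.
Take $q=z^m+sg+th$ and apply $\partial_s\partial_{\bar t}$ at $s=t=0$.
We get
\begin{equation}\label{eq:gh}
\nu\big(g\bar h\,(\Delta\psi)(z^m)\big)=0.
\end{equation}
Let $\chi\in C_c^\infty([0,\infty))$ be constant near $0$, with $\int\chi(t)t^{m-1}\,dt=0$.
The radial function $\chi(|w|^{2/m})$ has integral zero, so it equals $\Delta\psi$ for some $\psi\in C_c^\infty(\Cpx)$.
Thus~\eqref{eq:gh} gives $\nu(g\bar h\,\chi(|z|^2))=0$.

Fix $L>0$.
Choose $\chi_0$ equal to $1$ on $[0,L]$ and supported in $[0,L+1]$, and choose a nonzero $\chi_1\ge0$ supported in $[L+2,L+3]$.
The moment condition holds for $\chi=\chi_0-c_m\chi_1$, with constants $c_m$ that tend to $0$ as $m\to\infty$.
Hence $\nu(g\bar h\,\chi_0(|z|^2))=0$ for all $g$ and $h$.
The compactly supported distribution $\chi_0(|z|^2)\nu$ annihilates all polynomials in $u$ and $\bar u$, so it is zero.
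As $L$ was arbitrary, $\nu=0$.
\end{proof}

\begin{thm}\label{thm:current}
There is a closed positive current $T$ of bidimension $(1,1)$, supported in $\Sc$, such that for every monic $p$ and every $F\in C_c(\Cpx^{1+d})$,
\[
T\big(F\,\tfrac i2\,dp\wedge d\bar p\big)=\int F\,dB_p .
\]
\end{thm}
\begin{proof}
We claim that, for all polynomials $f$ and $g$, there is a unique complex Radon measure $B(f,g)$ on $\Sc$ such that
\begin{equation}\label{eq:Bfg}
4\int\psi\circ q\,dB(f,g)=\int f\bar g\,(\Delta\psi\circ q)\,dB_q
\end{equation}
for all monic $q$ and all $\psi\in C_c^\infty(\Cpx)$.
Uniqueness is Lemma~\ref{lem:unique}.
For monic $p$, taking $G(w)=|w|^2$ in~\eqref{eq:recip} shows that $B(p,p)=B_p$.
For large $m$ we have
\[
4f\bar g=\sum_{c\in\{\pm1,\pm i\}}c\,\big(|z^m+f+cg|^2-|z^m+cg|^2\big),
\]
so the corresponding linear combination of measures $B_p$ serves as $B(f,g)$.
This proves the claim.
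By uniqueness, $B$ is sesquilinear and $B(g,f)=\overline{B(f,g)}$.

{\em Positivity.}
For large $m$ and $\eps>0$, we have
\[
B(f+\eps z^m,f+\eps z^m)=\eps^2B_{z^m+f/\eps}\ge0 .
\]
Letting $\eps\to0$ gives $B(f,f)\ge0$.
Hence $T_{jk}=B(u_j,u_k)$ defines a positive current $T$ by~\eqref{eq:Tjk}.

{\em The Leibniz rule.}
Take $G(w)=w^2\bar w$ in~\eqref{eq:recip}.
Since $\Delta G=8w$, we obtain $B(p^2,p)=2p\,B(p,p)$ for monic $p$.
Substitute $p=z^m+sf+tg$ and compare the coefficients of $s^2\bar t$.
This gives $B(f^2,g)=2f\,B(f,g)$ for all $f$ and $g$.
By polarization, $f\mapsto B(f,g)$ is a derivation.
Consequently
\begin{equation}\label{eq:leibniz}
B(f,g)=\sum_{j,k}\frac{\partial f}{\partial u_j}\,\overline{\frac{\partial g}{\partial u_k}}\;T_{jk}.
\end{equation}
In particular, the formula in the theorem holds.

{\em Closedness.}
As $T$ is real, it is enough to show that $T(d(F\,du_j))=0$ for all test functions $F$.
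That is, we must show that the distribution
\[
F\mapsto\sum_k\int\frac{\partial F}{\partial\bar u_k}\,dT_{jk}
\]
is zero.
Put $h(w)=\int u_j\,d\nu_{q-w}$.
By~\eqref{eq:leibniz} and~\eqref{eq:Bfg}, the value of this distribution at $F=\psi\circ q$ is
\[
\int(\partial_{\bar w}\psi)\circ q\,dB(u_j,q)
=\frac14\int h(w)\,\bar w\,\Delta\partial_{\bar w}\psi\,dA
=\int h'(w)\,\partial_{\bar w}\psi\,dA=0,
\]
because $h$ is a polynomial.
Lemma~\ref{lem:unique} finishes the proof.
\end{proof}

\begin{prop}\label{prop:i-iii}
Let $\sigma$ be the distribution of the pencil.
The restriction of $T$ to $\{|z|<1\}$ satisfies condition~{\rm(iii)} of Theorem~\ref{thm:main}.
\end{prop}
\begin{proof}
The restriction is positive and has compact support.
For $w=\rho e^{2i\theta}$, we have
\[
e^{-i\theta}\xi_k(w)=x_k(\theta)-(1-\rho)e^{i\theta}y_k^*.
\]
The spectrum of this operator lies within $|1-\rho|\,\|y_k\|$ of the real line.
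So the points of $\Sc$ over $w$ lie within $O(|1-\rho|)$ of $\{e^{2i\theta}\}\times e^{i\theta}\Reals^d$.

The measure $\nu_{z-w}$ is the joint Brown measure of $(w,\xi(w))$, and its holomorphic moments are continuous in $w$.
A compactly supported measure on $e^{i\theta}\Reals^d$ is determined by its holomorphic moments.
It follows that, as $\rho\to1$, the measure $\nu_{z-w}$ converges weakly to the image of $\mu_\theta$ under $v\mapsto(e^{2i\theta},e^{i\theta}v)$.
Hence, for continuous $F$,
\begin{equation}\label{eq:avg}
\frac1\pi\int_0^\pi\!\!\int F\,d\nu_{z-\rho e^{2i\theta}}\,d\theta\longrightarrow\int F\,d\sigma\qquad(\rho\to1).
\end{equation}

Let $\alpha$ have density $f$.
On $\{z\ne0\}$, put $F=f\circ r$ and $\gamma=\alpha-F\vartheta$, so that $\gamma$ pulls back to zero on $\Yc$.
Let $g(u)=\gamma_{r(u)}(u-r(u))$.
Then $\beta=\gamma-dg$ vanishes at every point of $\Yc$, and $\alpha=F\vartheta+dg+\beta$.

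Let $\chi=\chi(|z|)$ decrease from $1$ to $0$, with derivative $O(1/\delta)$ supported in $(1-\delta,1)$.
Since $T$ is closed, $T(d\chi\wedge dg)=0$ and
\[
T(\chi\,d\alpha)=-T(d\chi\wedge\alpha)=-T(F\,d\chi\wedge\vartheta)-T(d\chi\wedge\beta).
\]
The form $d\chi\wedge\beta$ is bounded on $\Sc$, uniformly in $\delta$, and it is supported in $\{1-\delta<|z|<1\}$.
So the last term tends to $0$ as $\delta\to0$.
Next, $d\chi\wedge\vartheta=\frac{\chi'(|z|)}{2\pi|z|}\cdot\frac i2\,dz\wedge d\bar z$.
By Theorem~\ref{thm:current} with $p=z$, the term $-T(F\,d\chi\wedge\vartheta)$ is the average of the left side of~\eqref{eq:avg} against the probability density $-\chi'(\rho)$.
It therefore tends to $\int f\,d\sigma$.
\end{proof}

\section{Currents and almost holomorphic surfaces}
\label{sec:surf}

This section involves no operators.
Fix a compactly supported probability measure $\sigma$ on $\Yc$.

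\begin{prop}\label{prop:dual}
Conditions {\rm(iii)} and {\rm(iv)} of Theorem~\ref{thm:main} are equivalent.
\end{prop}
\begin{proof}
Clearly (iii) implies (iv).
Assume (iv), and put $L(\alpha)=\int f\,d\sigma$ for each real form $\alpha$ having a density $f$.
The form $\alpha_0=\frac12\sum_j\operatorname{Im}(\bar u_j\,du_j)$ has a density, and $d\alpha_0=\Omega$.
If $\kappa\ge0$ is smooth and nondecreasing, then $d(\kappa(|u|^2)\alpha_0)\ge\kappa(|u|^2)\Omega$ on complex lines.

Let $K$ be a closed ball about the origin containing $\supp\sigma$.
Suppose that $\alpha$ has a density and that $d\alpha$ is nonnegative on complex lines at the points of $K$.
For $\eps>0$, the form $d(\alpha+\eps\alpha_0)$ is positive on complex lines on a larger ball.
Adding $\kappa(|u|^2)\alpha_0$, where $\kappa(|u|^2)$ vanishes on $K$ and grows fast enough, we make the derivative nonnegative on complex lines everywhere.
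This does not change the value of $L$.
Thus $L(\alpha)\ge-\eps L(\alpha_0)$ for all $\eps>0$, and so $L(\alpha)\ge0$.

Hence $L$ defines a positive functional on the space of $(1,1)$--parts of the forms $d\alpha|_K$.
This space contains the order unit $\Omega$.
By the M.~Riesz extension theorem, the functional extends to a positive functional on all continuous real $(1,1)$--forms on $K$.
The extension is the required current.
\end{proof}

\begin{lemma}\label{lem:nomass}
If $T$ satisfies {\rm(iii)}, then $\supp\partial T\subseteq\Yc$ and $\|T\|(\Yc)=0$.
\end{lemma}
\begin{proof}
A form that vanishes at the points of $\Yc$ has density $0$.
This gives the first assertion.
Let $\chi$ be smooth and compactly supported, with $\chi(t)=t$ near $0$.
With $\varphi$ as in~\S\ref{subsec:Y}, put $\alpha_\eps=d^c(\eps^2\chi(\varphi/\eps^2))$ for small $\eps$.
This form vanishes on $\Yc$, so $T(d\alpha_\eps)=0$.
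As $\eps\to0$, the forms $d\alpha_\eps$ stay bounded on $\supp T$ and converge pointwise to $1_\Yc\,dd^c\varphi$.
Since $dd^c\varphi$ is strictly positive on $\Yc$, we get $\|T\|(\Yc)=0$.
\end{proof}

For a map $u$ from a Riemann surface to a complex Euclidean space, write $|\partial u|^2$ and $|\dbar u|^2$ for the densities $|u_\zeta|^2\,dA$ and $|u_{\bar\zeta}|^2\,dA$, where $\zeta$ is a local coordinate.
They do not depend on the coordinate, and $u^*\Omega=|\partial u|^2-|\dbar u|^2$.

\begin{prop}\label{prop:surf}
Assume {\rm(iii)}.
Then there are positive integers $N_j$, compact bordered Riemann surfaces $\Sigma_j$ without closed components, and smooth maps $u^{(j)}$ from $\Sigma_j$ into a fixed ball of $\Cpx^{1+d}$, such that
\begin{itemize}
\item[(a)] $u^{(j)}(\partial\Sigma_j)\subseteq\Yc$;
\item[(b)] $N_j^{-1}\int|\dbar u^{(j)}|^2\to0$, and $N_j^{-1}\int|\partial u^{(j)}|^2$ is bounded;
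\item[(c)] $N_j^{-1}\int_{\partial\Sigma_j}(u^{(j)})^*(F\vartheta)\to\int F\,d\sigma$ for every polynomial $F$ in $u$ and $\bar u$.
\end{itemize}
\end{prop}
\begin{proof}
All chains and maps below lie in a fixed ball, and $c$ denotes constants that do not depend on $\delta$ or $\eps$.

{\em Step 1: a polyhedral chain.}
Let $T_\delta$ be the convolution of $T$ with a smooth probability density supported in the ball of radius $\delta$.
It is a normal positive current of mass $T(\Omega)$, and its boundary is supported within $\delta$ of $\Yc$.

By (F1), $\partial T_\delta=Q+\partial S$, where $Q$ is polyhedral and supported within $2\delta$ of $\Yc$, and $\Mass(S)\le\delta$.
Thus $T_\delta-S$ has boundary $Q$.
Apply (F2) to $T_\delta-S$, obtaining a polyhedral chain $C_1$ with $\Flat(Q-\partial C_1)\le\delta$.
By (F3), $Q-\partial C_1=Z+\partial C_2$, where $Z$ and $C_2$ are polyhedral and have total mass at most $2\delta$.
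The chain $Z$ is a cycle, so it bounds a cone $C_3$ of mass at most $c\delta$.
For $C=C_1+C_2+C_3$, we have
\[
\partial C=Q,\qquad\Mass(C)\le T(\Omega)+c\delta,\qquad\Flat(C-T_\delta)\le c\delta .
\]
Therefore, as $\delta\to0$, we have $C\to T$ weakly and $\Mass(C)-C(\Omega)\to0$.

Write $C$ as a combination of the triangles of a finite simplicial complex.
The requirement that $\partial C$ vanish on the edges not contained in $\supp Q$ is a system of linear equations with integer coefficients.
After an arbitrarily small change, we may thus assume that $NC$ has integer coefficients for some positive integer $N$, while $\supp\partial C\subseteq\supp Q$.

{\em Step 2: a Riemann surface.}
Take as many oriented copies of each triangle as its coefficient in $NC$ indicates.
Along each edge, glue oppositely oriented sides in pairs for as long as this is possible.
The result is a compact oriented surface $\Sigma$ with a map $u:\Sigma\to\Cpx^{1+d}$.
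The map is isometric on each triangle, carries $\Sigma$ to the chain $NC$, and carries $\partial\Sigma$ into $\supp Q$.
The flat metric, which has finitely many cone points and corners, makes $\Sigma$ a bordered Riemann surface.
Since $u$ is conformal, $|\partial u|^2+|\dbar u|^2$ is the area element.
Hence
\[
\frac2N\int_\Sigma|\dbar u|^2=\Mass(C)-C(\Omega).
\]

The map $u$ is continuous and belongs to $W^{1,2}$.
So it can be approximated, both uniformly and in $W^{1,2}$, by smooth maps.
Letting $\delta\to0$, we obtain smooth maps $u^{(j)}$ that satisfy~(b), whose boundary values approach $\Yc$ uniformly, and for which
\[
N_j^{-1}\int(u^{(j)})^*\beta\to T(\beta)
\]
for all smooth $2$--forms $\beta$.
Taking $\beta$ to be a function times $\Omega$, we see that the push--forwards of the measures $N_j^{-1}(|\partial u^{(j)}|^2+|\dbar u^{(j)}|^2)$ converge weakly to $\|T\|$.

{\em Step 3: the boundary.}
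Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
For small $\eps$, put
\[
r_\eps(u)=u+\chi(\varphi(u)/\eps^2)\,(r(u)-u).
\]
This is a smooth map of $\Cpx^{1+d}$.
It equals $r$ near $\Yc$, it is the identity outside $\{\varphi\le2\eps^2\}$, and its derivative on our ball is bounded independently of $\eps$.
For large $j$, the map $r_\eps\circ u^{(j)}$ satisfies~(a).
Moreover,
\[
\limsup_jN_j^{-1}\int|\dbar(r_\eps\circ u^{(j)})|^2\le c\,\|T\|(\{\varphi\le2\eps^2\}).
\]
By Lemma~\ref{lem:nomass}, the right side tends to $0$ with $\eps$.
If $\alpha$ has density $f$, then so does $r_\eps^*\alpha$.
By Stokes' theorem and~(iii),
\[
N_j^{-1}\int_{\partial\Sigma_j}(r_\eps\circ u^{(j)})^*\alpha\longrightarrow T(d\,r_\eps^*\alpha)=\int f\,d\sigma .
\]
We apply this to $\alpha=F\vartheta$, cut off near $z=0$, for the countably many monomials $F$.
A diagonal sequence with $\eps\to0$ then satisfies (a), (b) and~(c).
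Discarding closed components preserves these properties.
\end{proof}

\section{Construction of pencils}
\label{sec:constr}

We first attach a projection to a bordered Riemann surface, in such a way that almost holomorphic functions almost preserve its range.
Write $P^\perp=1-P$.

\begin{lemma}\label{lem:hardy}
Let $\Sigma$ be a compact bordered Riemann surface without closed components.
There are a semifinite von Neumann algebra $(\Nc,\Tr)$ containing $L^\infty(\partial\Sigma)$ unitally, and a projection $P\in\Nc$, with the following properties.
\begin{itemize}
\item[(a)] If $e\in\Nc$ is a nonzero projection of finite trace, then $e\Nc e$, with its normalized trace, embeds in $R^\omega$.
\item[(b)] For $f\in C^\infty(\Sigma)$, acting through its boundary values,
\[
\|P^\perp fP\|_2^2\le\frac1\pi\int_\Sigma|\dbar f|^2,\qquad
\|PfP^\perp\|_2^2\le\frac1\pi\int_\Sigma|\partial f|^2 .
\]
\item[(c)] For $f,g\in C^\infty(\Sigma)$,
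\[
\Tr(PfP^\perp gP)-\Tr(PgP^\perp fP)=\frac1{2\pi i}\int_{\partial\Sigma}g\,df .
\]
\end{itemize}
\end{lemma}
\begin{proof}
Taking direct sums, we may assume that $\Sigma$ is connected.
Its interior is $\Disc/\Gamma$, where $\Disc$ is the unit disc and $\Gamma$ is a finitely generated free Fuchsian group, possibly trivial.
We have $\partial\Sigma=O/\Gamma$, where the open set $O\subseteq\partial\Disc$ is the complement of the limit set.
The limit set is null, because its harmonic measure descends to a harmonic function on $\Sigma$ that vanishes on $\partial\Sigma$.
Choose a fundamental domain $F\subseteq O$ consisting of finitely many arcs, with closure contained in $O$.

Let $m$ be normalized Lebesgue measure on $\partial\Disc$.
Being free, $\Gamma$ lifts to $SU(1,1)$.
It then acts unitarily on $L^2(m)$ by the operators $\eta\mapsto(\gamma')^{1/2}\,\eta\circ\gamma$, and these preserve the Hardy space $H^2$.
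Let $\Nc$ be the commutant of this action.
It contains the projection $P$ onto $H^2$ and the multiplication operators by $\Gamma$--invariant functions.
Since $L^2(m)\cong\ell^2(\Gamma)\otimes L^2(F)$, we have
\[
\Nc\cong L(\Gamma)\,\bar\otimes\,B(L^2(F)).
\]
We give $\Nc$ the tensor product trace, for which $\|A\|_2$ is the Hilbert--Schmidt norm of $A1_F$.
Free groups are residually finite, so (a) holds.

Let $h$ be the harmonic function on $\Sigma$ with the same boundary values as $f$.
We will show that
\begin{equation}\label{eq:douglas}
\|P^\perp fP\|_2^2=\frac1\pi\int_\Sigma|\dbar h|^2 .
\end{equation}
Lift $h$ to $\Disc$ and write $h=h_1+k$, with $h_1,\bar k\in H^2$.
Both summands are smooth up to $O$, and $k\circ\gamma-k$ is constant for each $\gamma\in\Gamma$.
If $\eta$ is smooth and supported in the interior of $F$, then
\[
P^\perp fP\eta=kP\eta-P(k\eta),\qquad
(P^\perp fP\eta)(s)=\int\frac{k(s)-k(t)}{1-s\bar t}\,\eta(t)\,dm(t).
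\]
Therefore
\begin{equation}\label{eq:kernel}
\|P^\perp fP\|_2^2=\int_F\int_{\partial\Disc}\frac{|k(s)-k(t)|^2}{|s-t|^2}\,dm(s)\,dm(t).
\end{equation}

Let $\Pi$ denote Poisson extension, and put $w=\Pi(|k|^2)-|k|^2$.
Adding a constant to $k$ does not change $w$, so $w$ is $\Gamma$--invariant.
It descends to a smooth function on $\Sigma$ that vanishes on $\partial\Sigma$ and satisfies $\Delta w=-4|h_{\bar\zeta}|^2$.
For $t\in O$, the inner integral in~\eqref{eq:kernel} equals
\[
\lim_{\rho\to1}\frac{\Pi(|k-k(t)|^2)(\rho t)}{1-\rho^2}
=\lim_{\rho\to1}\frac{w(\rho t)+|k(\rho t)-k(t)|^2}{1-\rho^2}
=-\frac12\,\frac{\partial w}{\partial n}(t).
\]
Green's formula on $\Sigma$ now gives~\eqref{eq:douglas}.
Applying~\eqref{eq:douglas} to $\bar f$ gives $\|PfP^\perp\|_2^2=\frac1\pi\int|\partial h|^2$.

By Stokes' theorem,
\[
\frac1\pi\int_\Sigma\big(|\partial f|^2-|\dbar f|^2\big)=\frac1{2\pi i}\int_{\partial\Sigma}\bar f\,df ,
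\]
and the same holds with $h$ in place of $f$.
This proves~(c) for $g=\bar f$, and the general case follows by polarization.
Finally, Dirichlet's principle says that $\int(|\partial h|^2+|\dbar h|^2)\le\int(|\partial f|^2+|\dbar f|^2)$.
Since the differences of the two terms agree, the inequality holds for each term separately.
This gives~(b).
\end{proof}

\begin{prop}\label{prop:iii-ii}
Condition {\rm(iii)} of Theorem~\ref{thm:main} implies condition~{\rm(ii)}.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:hardy} to the surfaces $\Sigma_j$ of Proposition~\ref{prop:surf}, and divide the trace of $\Nc_j$ by $N_j$.
We work in the algebra of norm--bounded sequences $A=(A_j)$ with $A_j\in\Nc_j$, and we suppress the index $j$.
Let $\Ic$ be the two--sided ideal of sequences that are bounded in $\|\cdot\|_2$.
Write $A\equiv A'$ if $\|A_j-A_j'\|_2\to0$.
This relation is preserved by adjoints, and by multiplication on either side by bounded sequences.

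The boundary values of the coordinates of $u^{(j)}$ define commuting normal elements $U,\Xi_1,\ldots,\Xi_d$.
By Proposition~\ref{prop:surf}(a), $U$ is unitary and $\Xi_k^*=\Xi_kU^*$.
By Proposition~\ref{prop:surf}(b) and Lemma~\ref{lem:hardy}(b),
\begin{equation}\label{eq:almost}
P^\perp UP\equiv0,\qquad P^\perp\Xi_kP\equiv0 ,
\end{equation}
and $[P,F]\in\Ic$ for every $F$ in the $*$--algebra generated by $U$ and the $\Xi_k$.
We use the same letter $F$ for a polynomial in $u$ and $\bar u$ and for its value at $(U,\Xi)$.

{\em Step 1: a finite corner.}
Let $Q=UPU^*$ and $E=P-Q\in\Ic$.
By~\eqref{eq:almost}, $P^\perp Q\equiv0$, and so
\[
E^2-E=P^\perp Q+QP^\perp\equiv0 .
\]
Let $e=1_{[1/2,\infty)}(E)$.
Since $|t-1_{[1/2,\infty)}(t)|\le2|t^2-t|$ for real $t$, we have $e\equiv E$.
Thus $e\in\Ic$ is a sequence of projections of bounded trace, and
\begin{equation}\label{eq:e}
PQ^\perp\equiv e,\qquad Pe\equiv e,\qquad eQ^\perp\equiv e .
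\end{equation}

Apply Lemma~\ref{lem:hardy}(c) with $f=U$ and $g=U^*F$.
By Proposition~\ref{prop:surf}(c), the right side tends to $\int F\,d\sigma$.
The second term on the left tends to $0$, since $PU^*FP^\perp\in\Ic$ and $P^\perp UP\equiv0$.
The first term is $\Tr\big((PQ^\perp)(Q^\perp FP)\big)$, and $Q^\perp FP\in\Ic$.
By~\eqref{eq:e}, this term differs by $o(1)$ from $\Tr(eQ^\perp FPe)$, and hence from $\Tr(eFe)$.
We conclude that
\begin{equation}\label{eq:trace}
\Tr(eFe)\longrightarrow\int F\,d\sigma .
\end{equation}
In particular, $\Tr(e)\to1$.

Let $(\widetilde\Mcal,\tilde\tau)$ be the tracial ultraproduct of the algebras $e_j\Nc_je_j$, and let $\Phi(F)\in\widetilde\Mcal$ be the class of $eFe$.
Then $\tilde\tau(\Phi(F))=\int F\,d\sigma$.
By Lemma~\ref{lem:hardy}(a), every finitely generated von Neumann subalgebra of $\widetilde\Mcal$ embeds in $R^\omega$.

{\em Step 2: a recursion for $\Phi$.}
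For $n\ge1$, we have $Q^\perp U^nP=UP^\perp U^{n-1}P\equiv0$.
Using~\eqref{eq:e} and taking adjoints, we get
\begin{equation}\label{eq:Un}
\Phi(U^n)=0\qquad(n\ne0).
\end{equation}
Now let $\Xi=\Xi_k$.
Conjugating~\eqref{eq:almost} by $U$ gives $Q^\perp\Xi Q\equiv0$, so $e\,\Xi Q\equiv0$.
We also have $P^\perp\Xi e\equiv0$.
Taking adjoints and using $\Xi^*=\Xi U^*$, we get $e\,\Xi\,U^*P^\perp U\equiv0$.
Since $U^*PU-Q=E+U^*EU$, it follows that
\[
e\,\Xi\equiv e\,\Xi\,(U^*PU-Q)\equiv e\,\Xi e+e\,\Xi^*e\,U .
\]
Put $Y_k=\Phi(\Xi_k)$.
Multiplying the last relation on the right by $Fe$, we obtain
\begin{equation}\label{eq:rec}
\Phi(\Xi_kF)=Y_k\,\Phi(F)+Y_k^*\,\Phi(UF).
\end{equation}

{\em Step 3: the pencil.}
Let $\eta_k(z)=Y_k+zY_k^*$.
From~\eqref{eq:Un} and~\eqref{eq:rec}, induction on $l$ gives
\begin{equation}\label{eq:fourier}
\Phi(U^n\,\Xi_{k_1}\cdots\Xi_{k_l})=\int_{|z|=1}z^n\,\eta_{k_1}(z)\cdots\eta_{k_l}(z)\,dm(z)
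\end{equation}
for all integers $n$.
The $\Xi_k$ commute, so $\eta_k\eta_{k'}$ and $\eta_{k'}\eta_k$ have the same Fourier coefficients and are equal.
Put $\tilde a_k=Y_k+Y_k^*$ and $\tilde b_k=-i(Y_k-Y_k^*)$.
Then
\[
\tilde a_k\cos\theta+\tilde b_k\sin\theta=e^{-i\theta}\eta_k(e^{2i\theta}),
\]
so $(\tilde a_k)$, $(\tilde b_k)$ is a commuting pencil.
Applying $\tilde\tau$ to~\eqref{eq:fourier}, we see that its distribution agrees with $\sigma$ on all functions $z^n\lambda_{k_1}\cdots\lambda_{k_l}$.
These span a self--adjoint algebra of functions on $\Yc$ that separates points.
By the Stone--Weierstrass theorem, the distribution of the pencil is $\sigma$.
The algebra that the pencil generates embeds in $R^\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:i-iii} gives (i)$\Rightarrow$(iii), Proposition~\ref{prop:iii-ii} gives (iii)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is trivial.
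Proposition~\ref{prop:dual} gives (iii)$\Leftrightarrow$(iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
The real and imaginary parts of $a$ and $b$ form a commuting pencil of length $2$.
By Theorem~\ref{thm:main}, some commuting pencil in $R^\omega$ has the same distribution, and hence the same $\mu_\theta$ for every $\theta$.
Put $\tilde a=\tilde a_1+i\tilde a_2$ and $\tilde b=\tilde b_1+i\tilde b_2$.
Taking $\theta=0,\ \pi/2,\ \pi/4$ proves the first assertion.

The algebra generated by $\tilde a$ and $\tilde b$ embeds in a tracial ultraproduct of matrix algebras.
There, every normal element is represented by a bounded sequence of normal matrices, as one sees by approximating it by elements of finite spectrum and lifting their spectral projections.
Lift $\tilde a$, $\tilde b$ and $\tilde a+\tilde b$ separately in this way, and pass to a subsequence.
\end{proof}

\section{Questions left open}
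\label{sec:remarks}

Nothing above depends on this section.

The matrices in Theorem~\ref{thm:normal} are exactly normal, but they satisfy $A_j+B_j=C_j$ only approximately, as is usual for approximation through $R^\omega$.
We have not shown that the equation can be made exact.
For Hermitian matrices one simply replaces $C_j$ by $A_j+B_j$, but here this may destroy normality.
An exact version would seem to require holomorphic curves, in place of the almost holomorphic surfaces of Proposition~\ref{prop:surf}.

Our proof also depends on there being only two summands.
Normality of $a$, $b$ and $a+b$ forces normality along a whole real projective line, and this line bounds the disc on which the spectral current is built.
For normal $a$, $b$, $c$ and $a+b+c$ there is no such line.
The proposal of~\cite{CD09} may therefore have better prospects with three normal summands.

\end{document}
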